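\documentclass[11pt,oneside]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\SO{\mathrm{SO}}
\newcommand\SU{\mathrm{SU}}
\newcommand\dd{\mathrm{d}}
\newcommand\C{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\RR{\mathcal{R}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\Hol{Hol}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Frame flows on four-manifolds]{Frame flows and holonomy\\ on $1/48$-pinched four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
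We prove that the frame flow of a smooth, closed, oriented four-manifold with pointwise $1/48$-pinched negative curvature is ergodic if and only if the holonomy group is $\SO(4)$. This confirms Brin's holonomy conjecture in that range, and it implies equidistribution of the holonomies of closed geodesics unless a finite cover is K\"ahler.
\end{abstract}

\subjclass[2020]{Primary 37D40; Secondary 37A25, 53C22, 53C29}
\keywords{Frame flow, holonomy, negative curvature, Killing spinor, Weitzenb\"ock formula}

\maketitle

\section{Introduction}

The holonomy group of a Riemannian manifold $M$ records parallel transport around all loops. When $M$ is compact and negatively curved, each nontrivial free homotopy class contains exactly one closed geodesic, and one may ask how much of the holonomy group these special loops can see. The question is governed by the frame flow, which moves an orthonormal frame by parallel transport along the geodesic tangent to its first vector. Any reduction of the holonomy group obstructs the ergodicity of this flow. In this paper, we address the long-standing question of whether there are other obstructions.

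\subsection{Frame flows and holonomy}

Let $M$ be a closed, connected, oriented $n$-manifold with a $C^\infty$ metric of negative sectional curvature. We call $M$ \emph{pointwise $\delta$-pinched} if there is a function $K>0$ on $M$ such that
\begin{equation}\label{pinching}
-K(p)\leqslant\sec(\Pi)\leqslant-\delta K(p)\qquad\text{for every plane }\Pi\subseteq T_pM,
\end{equation}
and \emph{$\delta$-pinched} if $K$ can be taken constant. The frame flow acts on the bundle $FM$ of oriented orthonormal frames and preserves its natural volume. Brin and Gromov~\cite{BG} showed that it is ergodic for odd $n\neq7$. In even dimensions, K\"ahler manifolds are counterexamples, and these can be $1/4$-pinched. Brin~\cite[Conjectures 2.6 and 2.9]{Brin82} made two conjectures: that the frame flow is ergodic if $M$ is strictly $1/4$-pinched, and, more generally, that it is ergodic whenever $\Hol(M)=\SO(n)$. We refer to the second statement as the \emph{holonomy conjecture}. (Brin also predicted the Bernoulli property, which we do not discuss.)

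In dimension four, the first one not covered by \cite{BG}, ergodicity was proved for $\delta>0.8649$ by Brin and Karcher~\cite{BK} and for $\delta>0.2928\ldots$ by Ceki\'c, Lefeuvre, Moroianu, and Semmelmann~\cite{CLMS}. Zhang and Zhang~\cite{ZZ} recently established the quarter-pinching conjecture in all dimensions. For $\delta\leqslant1/4$, pinching alone cannot imply ergodicity, and a proof has to produce a parallel tensor from a non-ergodic flow. Our main result does so down to a pinching constant twelve times smaller than $1/4$.

\begin{theorem}\label{main}
Let $M$ be a closed, connected, oriented, negatively curved four-manifold which is pointwise $\delta$-pinched for some $\delta>4/193$. Then the frame flow of $M$ is ergodic if and only if $\Hol(M)=\SO(4)$. If it is ergodic, it is mixing; if it is not, a finite Riemannian cover of $M$ is K\"ahler.
\end{theorem}

Note that $1/48>4/193$. Theorem~\ref{main} has a direct consequence for closed geodesics. Parallel transport around a closed geodesic $\gamma$ rotates its normal space by an angle $\theta(\gamma)\in[0,\pi]$. Corollary~\ref{equid} states that, in the ergodic case, these angles are equidistributed with respect to $\frac2\pi\sin^2(\theta/2)\,\dd\theta$, as they are in constant curvature~\cite{PP,SW}. Since cocompact lattices in $\SO(4,1)$ are not K\"ahler groups~\cite{CT}, this holds, for example, for every $1/48$-pinched metric on a manifold that admits a real hyperbolic structure.

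We do not prove the holonomy conjecture in dimension four without any pinching. Remark~\ref{limit-remark} explains where our argument stops.

\subsection{Invariant vector fields and the two halves of \texorpdfstring{$\SO(4)$}{SO(4)}}

By an \emph{invariant normal field} we mean a smooth map $f$ on the unit tangent bundle $SM$ which assigns to each $v$ a unit vector $f(v)\perp v$, in such a way that $f(\dot\gamma)$ is parallel along every unit-speed geodesic $\gamma$. The model is $f(v)=Jv$ on a K\"ahler manifold. In dimension four, a non-ergodic frame flow gives rise to such a field on a finite cover~\cite{CLMS}, and $f$ is then the restriction of a homogeneous polynomial in $v$ of odd degree~\cite{GPSU}; see \S\ref{fields-sec}. We call the least such degree the \emph{degree} of $f$. Theorem~\ref{main} follows from the next result, whose first two parts need no pinching.

\begin{theorem}\label{degrees}
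Let $M$ be a closed, connected, oriented, negatively curved four-manifold, and let $f$ be an invariant normal field of degree $k=2j-1$.
\begin{itemize}
\item[(a)] If $k=1$, then $f(v)=Jv$ for a K\"ahler structure $J$.
\item[(b)] The degree $k$ is neither $3$ nor $5$.
\item[(c)] If $k\geqslant3$ and $M$ is pointwise $\delta$-pinched, then $\delta\leqslant j/(4j^3-4j^2+1)$.
\end{itemize}
\end{theorem}

The strategy of bounding the degree by an integral identity is that of \cite{GPSU,CLMS}, where the twisted Pestov identity is used. In dimension four, the splitting $\mathfrak{so}(4)=\Lambda^+\oplus\Lambda^-$ gives two such identities, one for each factor~\cite[\S9]{Homma}. We use both, in the unique proportion for which the curvature term does not change when a multiple of the Hodge star is added to the curvature operator. This makes Thorpe's trick~\cite{Thorpe} available, and it leads to the bound in (c), which decays like $k^{-2}$. For other uses of Thorpe's trick in the Bochner technique, see \cite{BM,Wink}.

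Part (c) is linear in nature, whereas (b) depends on the condition $|f|=1$. Its proof removes linear factors from $f$ one at a time. This is in the spirit of Uhlenbeck's factorization of harmonic maps~\cite{Uhl} and of Paternain's B\"acklund transformations for transparent connections on surfaces~\cite{Pat}.

\subsection{Overview}

In Section~\ref{spinor-sec}, we extend $f$ to complex tangent vectors and restrict it to the null cone. This produces in Proposition~\ref{spinor-prop} a nonzero polynomial $\sigma(x,y)$ of bidegree $(k+1,k-1)$ in two spinor variables, which satisfies the Killing spinor equation $D\sigma=0$. In Section~\ref{large-sec}, we prove the vanishing theorem for this equation that gives Theorem~\ref{degrees}(c).

Section~\ref{factor-sec} is algebraic. A parity argument and a comparison of Hilbert functions show that, for $k=3$ and $k=5$, the polynomial $\sigma$ splits into real quadratic factors wherever it is nonzero. Each factor corresponds either to an almost complex structure or to a unit vector field. In Section~\ref{small-sec}, we attach a divergence inequality to each factor, and we show in Lemma~\ref{cutoff} that the zeros of $\sigma$ can be cut off at negligible cost. A suitable combination of the inequalities then contradicts negative sectional curvature (Proposition~\ref{small-prop}). We assemble these results in Section~\ref{final-sec}.

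\subsection{Notation}

From now on, $M$ is a closed, connected, oriented four-manifold with $\sec\leqslant-\kappa<0$. We identify vectors with $1$-forms, and $\Lambda^2$ with $\mathfrak{so}(4)$ by $(e\wedge e')u=\langle e,u\rangle e'-\langle e',u\rangle e$. We define the symmetric operator $\RR$ on $\Lambda^2$ by
\[
\nabla^2_{e,e'}-\nabla^2_{e',e}=\RR(e\wedge e').
\]
With this sign, $\langle\RR z,z\rangle=-\sec(z)$ for a unit decomposable $z$, so that $\RR=\mathrm{Id}$ in curvature $-1$. The letter $C$ denotes a positive constant which may depend on $M$ and $\sigma$ and may change between occurrences.

\section{Invariant fields and Killing spinors}\label{spinor-sec}

\subsection{Background on quaternions and spinors}\label{background-sec}

An oriented orthonormal frame identifies $T_pM$ with the quaternions $\HH$, on which $\SO(4)=(\SU(2)\times\SU(2))/\{\pm1\}$ acts by $v\mapsto avb^{-1}$. The Lie algebras of the two factors are $\Lambda^+$ and $\Lambda^-$. We have $\HH\otimes\C=M_2(\C)$, and quaternionic conjugation extends $\C$-linearly to the adjugate $v\mapsto v^*$. The metric extends to $\langle v,w\rangle=\frac12\tr(vw^*)$, and we put $q(v)=\langle v,v\rangle=\det v$.

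For $x,y\in\C^2$, let
\[
[x,y]=x_1y_2-x_2y_1,\qquad x\otimes y=x\,[y,\cdot\,]\in M_2(\C),\qquad\hat x=(-\bar x_2,\bar x_1).
\]
The \emph{null cone} $\{q=0\}$ consists of the matrices $x\otimes y$, and $(a,b)$ sends $x\otimes y$ to $ax\otimes by$. One checks that
\begin{equation}\label{rules}
\tr(x\otimes y)=[y,x],\qquad(x\otimes y)^*=-y\otimes x,\qquad\langle u,x\otimes y\rangle=\tfrac12[uy,x],
\end{equation}
and that complex conjugation with respect to $\HH$ sends $x\otimes y$ to $\hat x\otimes\hat y$. Since $q$ is irreducible, a polynomial vanishing on the null cone is divisible by $q$.

Let $V_{j,j'}$ be the space of polynomials of degree $2j$ in $x$ and $2j'$ in $y$, with the $L^2$ norm for the invariant probability measure on $S^3\times S^3$. For $j+j'\in\mathbb{Z}$, it is an irreducible representation of $\SO(4)$, and we use the same symbol for the associated bundle over $M$. For a section $\sigma$ of $V_{j,j'}$, define a section of $V_{j+1/2,j'+1/2}$ by
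\[
(D\sigma)(x,y)=(\nabla_{x\otimes y}\sigma)(x,y).
\]
The operator $D$ satisfies the Leibniz rule. Solutions of $D\sigma=0$ are known as \emph{Killing spinors}, in the sense of Walker and Penrose~\cite{WP}. In the Clebsch--Gordan decomposition
\begin{equation}\label{CG}
T\otimes V_{j,j'}=\bigoplus\nolimits_{\pm,\pm}V_{j\pm1/2,\,j'\pm1/2},
\end{equation}
where summands with a negative index are omitted, the equation says that $\nabla\sigma$ has no component in the top summand.

\subsection{Invariant normal fields}\label{fields-sec}

We use the following known results.

\begin{theorem}[Brin~\cite{Brin75}; see also \cite{Lef} and {\cite[\S3]{CLMS}}]\label{reduction}
If the frame flow of $M$ is not ergodic, then the principal $\SO(3)$-bundle $FM\to SM$ has a smooth, flow-invariant reduction to a proper closed subgroup $H<\SO(3)$. If the frame flow is ergodic, then it is mixing.
\end{theorem}

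\begin{theorem}[Guillarmou--Paternain--Salo--Uhlmann~{\cite[Theorem 4.1]{GPSU}}]\label{finite}
Let $E\to M$ be a Hermitian bundle with a unitary connection. A smooth section of the pullback of $E$ to $SM$ which is parallel along the geodesic flow has a finite expansion in fiberwise spherical harmonics.
\end{theorem}

The next lemma is contained in \cite{CLMS}; we recall the short proof.

\begin{lemma}\label{field-lemma}
If the frame flow of $M$ is not ergodic, then a finite cover of $M$ has an invariant normal field. Every invariant normal field is the restriction of a smooth section $F$ of $\mathrm{Sym}^kT^*\otimes T$, with $k$ odd, such that for all complex tangent vectors $v$
\begin{equation}\label{F-eqs}
\langle F(v),v\rangle=0,\qquad q(F(v))=q(v)^k,\qquad(\nabla_vF)(v)=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be the reduction in Theorem~\ref{reduction}, and let $H^0$ be the identity component of $H$. A component of $P/H^0$ is a finite cover of $SM$. As $\pi_1(SM)=\pi_1(M)$, it equals $SM'$ for a finite cover $M'\to M$. The group $H^0$ is trivial or a circle, so it fixes a unit vector of $\mathbb{R}^3$, and this vector defines an invariant normal field on $M'$.

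If $f$ is an invariant normal field, then $f(v)+f(-v)$ is normal and parallel along geodesics. It has constant length, since the geodesic flow is transitive. If it were nonzero, it would give an even map $S^3\to S^3$ homotopic to the identity, but even maps of $S^3$ have even degree. Thus $f$ is odd. By Theorem~\ref{finite}, it is a finite sum of harmonics of odd degree, which we make homogeneous by inserting powers of $q$. The identities \eqref{F-eqs} hold on $SM$, and hence for all $v$.
\end{proof}

\subsection{Passage to the null cone}

We call a real homogeneous polynomial map $\Phi:\HH\to\im\HH$ of degree $2d$ \emph{spherical} if $\det\Phi=q^{2d}$. For such a map, we write
\begin{equation}\label{N-def}
N_\Phi(x,y)=\Phi(x\otimes y),\qquad\sigma_\Phi(x,y)=[N_\Phi(x,y)x,x].
\end{equation}
If $d\geqslant1$, then $N_\Phi$ has zero trace and determinant, so it is nilpotent.

\begin{prop}\label{spinor-prop}
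Let $f$ be an invariant normal field on $M$ of degree $k=2d+1$, and let $F$ be as in \eqref{F-eqs}. After possibly reversing the orientation, there is a smooth section $\sigma\not\equiv0$ of $V_{d+1,d}$ with $D\sigma=0$ and the following property. On the open set $U=\{p:\sigma_p\neq0\}$, we have $F(v)=\Phi(v)v$ and $\sigma=\sigma_\Phi$, where $\Phi$ is a smooth family of spherical maps of degree $2d$.
\end{prop}

\begin{proof}
Let $v=x\otimes y$. The matrices $v^*F(v)$ and $F(v)v^*$ have trace zero by \eqref{F-eqs}. The first has image in $\C y$, and the second annihilates $x$. Hence
\[
v^*F(v)=\sigma(x,y)\,y\otimes y,\qquad F(v)v^*=\sigma'(x,y)\,x\otimes x.
\]
Here $\sigma$ and $\sigma'$ are polynomials, because $y_1^2,y_2^2$ are coprime and so are $x_1^2,x_2^2$. They depend linearly and equivariantly on $F$, so they are smooth sections of $V_{d+1,d}$ and $V_{d,d+1}$, and \eqref{F-eqs} gives $D\sigma=D\sigma'=0$. Reversing the orientation exchanges their roles.

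On the null cone $\det F=0$, so $F(v)=x'\otimes y'$ for some $x',y'\in\C^2$. The condition $\tr(v^*F)=0$ reads $[x,x'][y',y]=0$, and thus one of $v^*F$ and $Fv^*$ vanishes. Therefore $\sigma_p\sigma'_p=0$ at each $p\in M$, and one of the two polynomials is zero.

Suppose that $\sigma'_p=0$. Then $\Phi=Fv^*/q$ is a polynomial, it is spherical of degree $2d$, and $F=\Phi v$. On the null cone $F=(N_\Phi x)\otimes y$, so $\sigma_p=\sigma_\Phi$ by \eqref{rules}. This proves the assertions about $U$.

It remains to show that $\sigma$ and $\sigma'$ do not both vanish on all of $M$. If they do, then $\sigma_\Phi=0$ at every point, so $x$ is an eigenvector of $N_\Phi(x,y)$ for all $x,y$. For $d=0$, this is impossible, as $\Phi$ is a nonzero constant matrix of trace zero. For $d\geqslant1$, nilpotence gives $N_\Phi x=0$. Then $F$ is divisible by $q$ everywhere, contrary to the minimality of $k$.
\end{proof}

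\section{Weitzenb\"ock formulas and large degrees}\label{large-sec}

This section contains the linear part of the argument, a vanishing theorem for Killing spinors in $V_{j,j-1}$.

\subsection{The two Weitzenb\"ock formulas}

The formulas in Lemma~\ref{weitz} are standard~\cite{Homma,SeW}. We derive them in order to fix the constants. Let $\omega^\pm_1,\omega^\pm_2,\omega^\pm_3$ be an orthonormal basis of $\Lambda^\pm$. Define self-adjoint operators on $T\otimes V_{j,j'}$ by
\[
B_\pm=-\sum\nolimits_r\omega_r^\pm\otimes\omega_r^\pm.
\]
A unit element of $\Lambda^+$ acts on $V_{j,j'}$ with eigenvalues $i\sqrt2\,m$, $|m|\leqslant j$, so the Casimir operator $-\sum_r(\omega^+_r)^2$ equals $2j(j+1)$. Comparing the Casimir operators of $T$, $V_{j,j'}$, and the summands in \eqref{CG}, we find that
\begin{equation}\label{B-values}
B_+=j\ \text{ on }V_{j+1/2,\,j'\pm1/2},\qquad B_+=-(j+1)\ \text{ on }V_{j-1/2,\,j'\pm1/2},
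\end{equation}
and likewise for $B_-$ and the second index. For a symmetric operator $S$ on $\Lambda^2$ and $\sigma\in V_{j,j'}$, put
\[
Q_\pm(S;\sigma)=\re\sum\nolimits_r\big\langle S(\omega_r^\pm)\sigma,\,\omega_r^\pm\sigma\big\rangle.
\]

\begin{lemma}\label{weitz}
Let $\sigma$ be a local smooth section of $V_{j,j'}$, and define vector fields $Y_\pm$ by $\langle Y_\pm,e\rangle=\re\langle B_\pm\nabla\sigma,e\otimes\sigma\rangle$. Then
\[
\dv Y_\pm=\langle B_\pm\nabla\sigma,\nabla\sigma\rangle-Q_\pm(\RR;\sigma).
\]
\end{lemma}

\begin{proof}
The operators $B_\pm$ are parallel. In an orthonormal frame $(e_i)$, we therefore have
\[
\dv Y_\pm-\langle B_\pm\nabla\sigma,\nabla\sigma\rangle=-\re\sum_{r,i,l}\langle\omega_r^\pm,e_i\wedge e_l\rangle\big\langle\omega_r^\pm\nabla^2_{e_l,e_i}\sigma,\sigma\big\rangle=\re\sum_r\big\langle\omega_r^\pm\RR(\omega_r^\pm)\sigma,\sigma\big\rangle.
\]
Since $\omega_r^\pm$ is skew-adjoint, the last expression is $-Q_\pm(\RR;\sigma)$.
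\end{proof}

\subsection{Estimating the curvature term}

On $V_{j,j-1}$, consider the combination
\[
Q=(j-1)Q_++(j+1)Q_-.
\]
The values of the two Casimir operators give, for the identity and the Hodge star,
\begin{equation}\label{Q-id}
Q(\mathrm{Id};\sigma)=4j(j^2-1)|\sigma|^2,\qquad Q(\ast;\sigma)=0.
\end{equation}
The form $Q(S;\sigma)$ need not be non-negative when $S\geqslant0$. We now show that its negative part is controlled by the values of $S$ on decomposable elements.

For unit $x,y\in\C^2$, let $n_+(x)\in\Lambda^+$ be the unit element which multiplies $x$ by $i/\sqrt2$, and define $n_-(y)\in\Lambda^-$ in the same way. The element
\[
z(x,y)=\big(n_+(x)-n_-(y)\big)/\sqrt2
\]
has unit length, and it is decomposable because its two components have equal lengths.

\begin{lemma}\label{rank-one}
Let $j\geqslant2$, $\sigma\in V_{j,j-1}$, and $\xi\in\Lambda^2$, and let $S_\xi=\langle\xi,\cdot\,\rangle\xi$. Then
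\[
Q(S_\xi;\sigma)\geqslant-\frac{4j^2(j+1)}{4j^2-1}\int_{S^3\times S^3}\langle\xi,z(x,y)\rangle^2\,|\sigma(x,y)|^2.
\]
\end{lemma}

\begin{proof}
By equivariance, we may assume that the components of $\xi$ are $\xi_+=a\omega$ and $\xi_-=b\omega'$, where $a,b\in\mathbb{R}$ and $\omega,\omega'$ act on $x,y$, respectively, by $\mathrm{diag}(i,-i)/\sqrt2$. Then
\begin{gather*}
Q(S_\xi;\sigma)=\re\big\langle\xi\sigma,\,(j-1)\xi_+\sigma+(j+1)\xi_-\sigma\big\rangle,\\
\sqrt2\,\langle\xi,z(x,y)\rangle=a(|x_1|^2-|x_2|^2)-b(|y_1|^2-|y_2|^2).
\end{gather*}
Both sides of the claimed inequality are Hermitian forms in $\sigma$ that are invariant under the diagonal torus. Hence it suffices to treat a unit multiple $\sigma$ of a monomial $x_1^{j+m}x_2^{j-m}y_1^{j-1+m'}y_2^{j-1-m'}$. With $u=\sqrt2\,am$ and $u'=\sqrt2\,bm'$, we have
\[
Q(S_\xi;\sigma)=L_1L_2,\qquad L_1=u+u',\quad L_2=(j-1)u+(j+1)u'.
\]
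By the beta integral, the means of $|x_1|^2-|x_2|^2$ and $|y_1|^2-|y_2|^2$ with respect to the density $|\sigma(x,y)|^2$ are $m/(j+1)$ and $m'/j$. The Cauchy--Schwarz inequality now gives
\[
\int_{S^3\times S^3}\langle\xi,z\rangle^2|\sigma(x,y)|^2\geqslant\frac{L_3^2}{4j^2(j+1)^2},\qquad L_3=ju-(j+1)u'.
\]
Finally, $2L_3=(2j-1)(j+1)L_1-(2j+1)L_2$. Since $(s-t)^2\geqslant-4st$, it follows that $L_3^2\geqslant-(4j^2-1)(j+1)L_1L_2$, which proves the lemma.
\end{proof}

\begin{prop}\label{large-prop}
Let $j\geqslant2$, and let $M$ be pointwise $\delta$-pinched with $\delta>j/(4j^3-4j^2+1)$. Then every smooth section $\sigma$ of $V_{j,j-1}$ with $D\sigma=0$ vanishes.
\end{prop}

\begin{proof}
By \eqref{B-values}, the operator $(j-1)B_++(j+1)B_-$ acts on the three lower summands
\[
V_{j+1/2,\,j-3/2},\qquad V_{j-1/2,\,j-1/2},\qquad V_{j-1/2,\,j-3/2}
\]
of $T\otimes V_{j,j-1}$ by $-2j$, $0$, and $-(j+1)(2j-1)$, respectively. As $D\sigma=0$, integrating Lemma~\ref{weitz} yields
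\begin{equation}\label{Q-negative}
\int_MQ(\RR;\sigma)\leqslant0.
\end{equation}

Fix a point of $M$, and let $S=\RR-\delta K\,\mathrm{Id}$. By \eqref{pinching}, $0\leqslant\langle Sz,z\rangle\leqslant(1-\delta)K$ for every unit decomposable $z$. Thorpe's trick~\cite{Thorpe} (see also \cite{BM}) states that a symmetric operator on $\Lambda^2\mathbb{R}^4$ which is non-negative on decomposable elements becomes positive semidefinite after adding a suitable multiple of $\ast$. Thus $S+t\ast=\sum_iS_{\xi_i}$ for some $t\in\mathbb{R}$ and $\xi_i\in\Lambda^2$. For a unit decomposable $z$ we have $\langle\ast z,z\rangle=0$, and so
\[
\sum\nolimits_i\langle\xi_i,z\rangle^2=\langle Sz,z\rangle\leqslant(1-\delta)K.
\]
Combining this with \eqref{Q-id} and Lemma~\ref{rank-one}, we obtain
\[
Q(\RR;\sigma)\geqslant4j(j+1)K\Big(\delta(j-1)-\frac{(1-\delta)j}{4j^2-1}\Big)|\sigma|^2.
\]
The expression in parentheses is positive by the assumption on $\delta$, so \eqref{Q-negative} forces $\sigma=0$.
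\end{proof}

\begin{remark}
The thresholds for $j=2,3,4$ are $2/17$, $3/73$, and $4/193$. Thus Proposition~\ref{large-prop} by itself is enough to prove Theorem~\ref{main} for $\delta>2/17$. The next two sections remove the cases $j=2,3$.
\end{remark}

\section{Factorization of spherical maps}\label{factor-sec}

Here we study a spherical map $\Phi$ of degree $2d\geqslant2$ with $N_\Phi\not\equiv0$. The kernel of the nilpotent matrix $N_\Phi$ is spanned, over the field $\C(x,y)$, by a vector $\chi=(\chi_1,\chi_2)$ of coprime polynomials, which is unique up to a constant and hence bihomogeneous. We then have
\begin{equation}\label{chi-def}
N_\Phi=c\,\chi\otimes\chi,
\end{equation}
where $c$ is a polynomial because $\chi_1^2$ and $\chi_2^2$ are coprime.

\begin{lemma}\label{chi-lemma}
Let $\Phi$ be spherical of degree $2d\geqslant2$ with $N_\Phi\not\equiv0$, and let $(m_1,m_2)$ be the bidegree of $\chi$. Then $m_1+m_2$ is odd and at most $d$. If $m_1+m_2=1$, then, up to a constant, $\chi=ax$ or $\chi=ay$ for a unit quaternion $a$.
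\end{lemma}

\begin{proof}
Let $\chi^\dagger(x,y)$ be the result of applying $\hat{\ }$ to the vector $\chi(\hat x,\hat y)$. It is again a pair of coprime polynomials. Since $\Phi$ is real, $\chi^\dagger$ also spans the kernel of $N_\Phi$, so $\chi^\dagger=\epsilon\chi$ for a constant $\epsilon$. The operation $\dagger$ is antilinear and $\hat{\hat x}=-x$, and therefore
\[
|\epsilon|^2\chi=\chi^{\dagger\dagger}=(-1)^{m_1+m_2+1}\chi.
\]
Thus $m_1+m_2$ is odd. If $\chi=Ax$ or $\chi=Ay$ for a matrix $A$, the same relation says that $A$ is proportional to its complex conjugate with respect to $\HH$. Then $A$ is a complex multiple of a unit quaternion.

For the upper bound, consider the graded ring $\mathcal{O}=\C[v,t]/(q(v)-t^2)$. It is a unique factorization domain, because the quadric is nondegenerate in five variables~\cite[Exercise II.6.5]{Har}. The matrix $\Phi+it^{2d}$ has determinant $q^{2d}-t^{4d}=0$. Hence
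\[
\Phi+it^{2d}=\psi\otimes\psi',\qquad\psi,\psi'\in\mathcal{O}^2,
\]
where $\psi_1,\psi_2$ are coprime and homogeneous of some degree $e$. Taking traces shows that the ideal $I=(\psi_1,\psi_2)$ contains $t^{2d}$.

The degree $n$ part of $\mathcal{O}/t\mathcal{O}$ is the space of polynomials of bidegree $(n,n)$ in $(x,y)$. By \eqref{chi-def}, we have $\psi\equiv c_1\chi\pmod t$ for a nonzero polynomial $c_1$; in particular, $e\geqslant1$. Being coprime, $\psi_1,\psi_2$ form a regular sequence, and so
\[
\dim(\mathcal{O}/I)_n=2e^2n+\mathrm{O}(1)\qquad(n\to\infty).
\]
The relations between $c_1\chi_1$ and $c_1\chi_2$ are the multiples of $(\chi_2,-\chi_1)$. Writing $l=n-e+1$, we obtain for large $n$
\[
\dim\big(\mathcal{O}/(I,t)\big)_n=(l+e)^2-2l^2+(l-m_1)(l-m_2)=(2e-m_1-m_2)n+\mathrm{O}(1).
\]
The filtration of $\mathcal{O}/I$ by powers of $t$ has at most $2d$ nonzero steps, and each is a quotient of a shift of $\mathcal{O}/(I,t)$. It follows that $2e^2\leqslant2d(2e-m_1-m_2)$, that is,
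\[
m_1+m_2\leqslant2e-e^2/d\leqslant d.\qedhere
\]
\end{proof}

\begin{lemma}\label{peel}
In the setting of Lemma~\ref{chi-lemma}, suppose that $\chi=ax$ or $\chi=ay$, and put $w(v)=av$ or $w(v)=av^*$, respectively. Then $\Phi=w\Phi'w^*$ for a spherical map $\Phi'$ of degree $2d-2$.
\end{lemma}

\begin{proof}
On the null cone we have $w^*\chi=0$. Hence $w^*\Phi=0$ there, and taking adjugates gives $\Phi w=0$. So $G=w^*\Phi/q$ is a real polynomial, with $\Phi=wG$ and $\det G=q^{2d-1}$.

At a point of the null cone where $\Phi\neq0$, the matrix $G$ has rank one, and $w$ is injective on its image. Then $wGw=0$ implies $Gw=0$. Such points are dense in the cone, so $\Phi'=Gw/q$ is a real polynomial. It satisfies $G=\Phi'w^*$, $\tr\Phi'=\tr\Phi/q=0$, and $\det\Phi'=q^{2d-2}$.
\end{proof}

By an \emph{elementary factor} of type $+$, $-$, or $0$ we mean, respectively, a polynomial
\[
p_J=[Jx,x],\qquad p_{J'}=[J'y,y],\qquad p_u=\langle u,x\otimes y\rangle,
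\]
where $J\in\Lambda^+$, $J'\in\Lambda^-$, and $u\in\HH$ are real and of unit length. Two elementary factors either agree up to sign or are coprime. Indeed, $p_u$ is irreducible, while $p_J$ vanishes on the two eigenlines of $J$, each of which determines $\pm J$.

\begin{prop}\label{factor-prop}
In the setting of Proposition~\ref{spinor-prop}, let $d\in\{1,2\}$, and let $U_0$ be a component of $U$. Locally on $U_0$, the section $\sigma$ is the product of a smooth positive function and $2d+1$ smooth elementary factors. Moreover, one of the following holds throughout $U_0$.
\begin{itemize}
\item[(A)] Factors of both types $+$ and $-$ occur.
\item[(B)] We have $\sigma=p_Js^2$ with $s=\lambda p_{u_1}\cdots p_{u_d}$. Here $J$ and $\lambda>0$ are smooth on $U_0$, and each $u_i$ is a smooth unit vector field defined on $U_0$ up to sign.
\end{itemize}
\end{prop}

\begin{proof}
On $U$ we have $N_\Phi\not\equiv0$, and $\chi$ is linear by Lemma~\ref{chi-lemma}. Thus $\Phi=w_1\Phi'w_1^*$ by Lemma~\ref{peel}, and $N_{\Phi'}\not\equiv0$. Repeating this step if $d=2$, we obtain
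\[
\Phi=w_1\cdots w_d\,\iota\,w_d^*\cdots w_1^*,
\]
with $\iota$ a unit imaginary quaternion.

The factors can be chosen smoothly in a local frame. Indeed, the real linear map $(a,b)\mapsto N_\Phi(x,y)(ax+by)$ on $\HH\oplus\HH$ has a one-dimensional kernel at every point of $U$, and this kernel lies in one of the two summands. It is therefore a smooth line bundle. Hence $w_1$ is locally smooth, as is $\Phi'=w_1^*\Phi w_1/q^2$, and the same argument applies to $\Phi'$.

On the null cone, $w_i=r_i\otimes l_i$, where $(r_i,l_i)$ is either $(a_ix,y)$ or $(-a_iy,x)$. For any matrix $A$, \eqref{rules} gives $w_iAw_i^*=[Al_i,l_i]\,r_i\otimes r_i$. Setting $l_0=x$, we find that
\begin{equation}\label{product}
\sigma=[\iota l_d,l_d]\prod_{i=1}^d[r_i,l_{i-1}]^2.
\end{equation}
Each bracket is nonzero on $U$ and is a real multiple of an elementary factor. The bracket $[r_i,l_{i-1}]$ has type $0$ if $l_{i-1}=l_i$, type $+$ if $(l_{i-1},l_i)=(x,y)$, and type $-$ if $(l_{i-1},l_i)=(y,x)$. The first bracket has type $+$ if $l_d=x$ and type $-$ if $l_d=y$.

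If some $l_i$ equals $y$, we are therefore in case (A). Otherwise, \eqref{product} has the form in (B), where $\pm u_1$ is determined by $[\chi,x]$ and the remaining data by unique factorization. The alternative is locally constant, so it is constant on $U_0$.
\end{proof}

\section{Divergence identities and small degrees}\label{small-sec}

We now show that neither case of Proposition~\ref{factor-prop} is compatible with negative curvature. No pinching is assumed in this section.

\subsection{Identities for elementary factors}

We regard a $1$-form $\alpha$ as the polynomial $\alpha(x\otimes y)$.

\begin{lemma}\label{each-factor}
Suppose that $D\sigma=0$ on an open set and that $\sigma=\lambda p_1\cdots p_n$, with $\lambda>0$ and the elementary factors $p_i$ smooth. Then $Dp_i=\alpha_ip_i$ for smooth real $1$-forms $\alpha_i$, and $\dd\log\lambda+\sum_i\alpha_i=0$.
\end{lemma}

\begin{proof}
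Remove the boundaries of the closed sets $\{p_i=\pm p_l\}$. Near each remaining point, $\sigma/\lambda$ is, up to sign, a product of powers of pairwise coprime smooth factors, and the Leibniz rule shows that $p_i$ divides $Dp_i$. Multiplication by $p_i$ is an injective bundle map, so divisibility extends from this dense set to all points, and the quotient $\alpha_i$ is smooth. It has bidegree $(1,1)$. It is real because $p_i$ and $Dp_i$ both satisfy $p(\hat x,\hat y)=\overline{p(x,y)}$. The last assertion is the Leibniz rule again.
\end{proof}

The next two lemmata are forms of classical identities for Hermitian surfaces (compare \cite{Gau}) and for conformal foliations by curves. For a unit $J\in\Lambda^\pm$, let $\rho(J)$ be the trace of the quadratic form of $\RR$ on the plane $J^\perp\subset\Lambda^\pm$.

\begin{lemma}\label{J-lemma}
Let $J$ be a local unit section of $\Lambda^+$ or $\Lambda^-$ with $Dp_J=\alpha p_J$, where $\alpha$ is a real $1$-form. Then
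\[
\dv\alpha\leqslant-|\alpha|^2-\rho(J).
\]
Moreover, $\rho(J)+\rho(J')\geqslant4\kappa$ for all unit $J\in\Lambda^+$ and $J'\in\Lambda^-$.
\end{lemma}

\begin{proof}
By symmetry, take $J\in\Lambda^+$. The map $J\mapsto p_J$ identifies $\Lambda^+\otimes\C$ with $V_{1,0}$, and $B_+$ has eigenvalues $1$ and $-2$ on $T\otimes\Lambda^+$. The hypothesis says that $\nabla J=\alpha\otimes J+\Xi$ with $B_+\Xi=-2\Xi$. As $J$ is real and of unit length, for every $1$-form $\beta$ we have
\[
\langle B_+(\alpha\otimes J),\beta\otimes J\rangle=0,\qquad\langle\Xi,\beta\otimes J\rangle=-\langle\alpha,\beta\rangle.
\]
Hence, in Lemma~\ref{weitz}, $Y_+=2\alpha$ and $\langle B_+\nabla J,\nabla J\rangle=4|\alpha|^2-2|\Xi|^2$.

The first of the two displayed relations shows that the projection of $\alpha\otimes J$ to the $(-2)$-eigenspace has squared length $|\alpha|^2/3$. The second then gives $|\Xi|^2\geqslant3|\alpha|^2$. Finally, $\omega\mapsto\omega J$ annihilates $\Lambda^-$ and $J$, and it multiplies lengths on $J^\perp$ by $\sqrt2$. Thus $Q_+(\RR;J)=2\rho(J)$, and the first claim follows.

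For the second, let $\omega_1,\omega_2$ and $\omega_1',\omega_2'$ be orthonormal bases of $J^\perp$ and $J'^\perp$. Then $\rho(J)+\rho(J')$ is the sum of $\langle\RR z,z\rangle$ over the four unit decomposable elements $z=(\omega_r\pm\omega_r')/\sqrt2$.
\end{proof}

\begin{lemma}\label{u-lemma}
Let $u$ be a local unit vector field with $Dp_u=\alpha p_u$, where $\alpha$ is a real $1$-form, and let $\mu=\frac13\dv u$. Then
\[
\dv(\alpha-2\mu u)\leqslant-3\kappa-6\mu^2.
\]
\end{lemma}

\begin{proof}
The hypothesis means that $\langle\nabla_vu,v\rangle=\alpha(v)\langle u,v\rangle+\mu'q(v)$ for some function $\mu'$. So $\nabla u$, which takes values in $u^\perp$, restricts on $u^\perp$ to $\mu'$ plus a skew map. This gives $\mu'=\mu$ and $\tr((\nabla u)^2)\leqslant3\mu^2$. Polarizing at $u$ gives $\alpha=\nabla_uu-\mu u$. The claim now follows from Bochner's identity
\[
\dv\big(\nabla_uu-(\dv u)u\big)=\Ric(u,u)+\tr\big((\nabla u)^2\big)-(\dv u)^2.\qedhere
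\]
\end{proof}

\subsection{Passage across the zero set}

The forms $\alpha_i$ may blow up where $\sigma$ vanishes. The following lemma will allow us to integrate by parts in spite of this.

\begin{lemma}\label{cutoff}
Let $\sigma$ be a smooth section of $V_{d+1,d}$ over $M$ with $D\sigma=0$, and let $U_0$ be a component of $\{\sigma\neq0\}$. Let $\varphi\in C^\infty(U_0)$ satisfy
\[
\big|\varphi-\log|\sigma|\big|\leqslant C,\qquad|\nabla\varphi|\leqslant C|\nabla\sigma|/|\sigma|.
\]
Then the Lipschitz functions $h_T=\min(1,\max(0,2+\varphi/T))$ have compact support in $U_0$. As $T\to\infty$, they increase to $1$, and $\|\nabla h_T\|_{L^2(U_0)}\to0$.
\end{lemma}

\begin{proof}
Only the last assertion needs proof. It suffices to show that
\begin{equation}\label{annuli}
\int_{\{\tau\leqslant|\sigma|^2\leqslant2\tau\}}\frac{|\nabla\sigma|^2}{|\sigma|^2}\leqslant C\qquad\text{for all }\tau>0,
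\end{equation}
since the support of $\nabla h_T$ is covered by $\mathrm{O}(T)$ such sets, and then $\|\nabla h_T\|_2^2\leqslant C/T$.

Fix unit $x_0,y_0\in\C^2$. Let $S$ be the function on $FM$ whose value at a frame is $\sigma(x_0,y_0)$, computed in that frame. Let $Z$ be the complex standard horizontal vector field on $FM$ associated with $x_0\otimes y_0$. Then $Z$ is divergence-free, and $ZS=0$. The field $W=[Z,\bar Z]$ is vertical, since the connection is torsion-free. We compute
\[
Z\Big(\frac{\bar S\,\bar ZS}{|S|^2+\tau}\Big)=\frac{\tau|\bar ZS|^2}{(|S|^2+\tau)^2}+\frac{\bar S\,WS}{|S|^2+\tau}.
\]
Integrating over $FM$ gives
\begin{equation}\label{FM-bound}
\int_{FM}\frac{\tau|\bar ZS|^2}{(|S|^2+\tau)^2}\leqslant\int_{\{S\neq0\}}\frac{|WS|}{|S|}.
\end{equation}

On a fiber of $FM$, doubly covered by $S^3\times S^3$, we have $S=\sigma(x,y)$ and $|WS|\leqslant C(|\partial_x\sigma|+|\partial_y\sigma|)$. If $\sigma(\cdot,y)\neq0$, it is a constant times a product of linear forms $[x,x^{(i)}]$ with unit $x^{(i)}$. Then $|\partial_x\sigma|/|\sigma(x,y)|\leqslant\sum_i|[x,x^{(i)}]|^{-1}$, and the integral of each term over $S^3$ is a finite absolute constant. The same holds in $y$, so the right-hand side of \eqref{FM-bound} is finite.

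On the same fiber, $\bar ZS=(\nabla_{\hat x\otimes\hat y}\sigma)(x,y)$. Since $x,\bar x,y,\bar y$ are algebraically independent, this function vanishes identically only if $\nabla\sigma=0$ at the base point. By finite dimensionality, $|\nabla\sigma|^2$ is at most a constant times the fiber integral of $|\bar ZS|^2$. As $|S|\leqslant C|\sigma|$, the bound \eqref{annuli} follows from \eqref{FM-bound}.
\end{proof}

\begin{prop}\label{small-prop}
A closed, oriented, negatively curved four-manifold has no invariant normal field of degree $3$ or $5$.
\end{prop}

\begin{proof}
Suppose otherwise, and let $\sigma$ and $U_0$ be as in Proposition~\ref{factor-prop}. All integrals and norms below are taken over $U_0$.

\textbf{Case (A).} Let $n_\pm\geqslant1$ be the number of factors of type $\pm$, and let $A_\pm$ be the sum of the corresponding forms $\alpha_i$ from Lemma~\ref{each-factor}. The product $P_\pm$ of these factors is determined by $\sigma$ up to sign, and $DP_\pm=A_\pm P_\pm$. Hence $A=n_-A_++n_+A_-$ is defined on all of $U_0$. In this sum, the two types have the same total weight $n_+n_-$, so Lemma~\ref{J-lemma} gives
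\[
\dv A\leqslant-\eta|A|^2-4\kappa
\]
for a constant $\eta>0$. Take $\varphi=\log|\sigma|$ in Lemma~\ref{cutoff}. Integrating against $h_T^2$, we obtain
\[
\int h_T^2\big(\eta|A|^2+4\kappa\big)\leqslant2\int h_T|\nabla h_T||A|\leqslant\eta\int h_T^2|A|^2+\eta^{-1}\|\nabla h_T\|_2^2.
\]
Letting $T\to\infty$ yields $\vol(U_0)=0$, a contradiction.

\textbf{Case (B).} We first check that $\varphi=2\log\lambda$ satisfies the hypotheses of Lemma~\ref{cutoff}. By compactness, $|\sigma|$, $|s|^2$, and $\lambda^2$ are comparable. The differential of $(J,s)\mapsto p_Js^2$, with $J$ restricted to the unit sphere, is injective, because $p_J$ and $s$ are coprime. Compactness and homogeneity therefore give $|\nabla s|/|s|\leqslant C|\nabla\sigma|/|\sigma|$. Moreover, $\lambda$ is a Lipschitz function of $s$. For $d=1$, it is a constant multiple of $|s|$. For $d=2$, $s$ is a real quadratic form in $v$ modulo $q$, and $\lambda$ is the difference between its largest and smallest eigenvalues. Hence $|\nabla\varphi|\leqslant C|\nabla\sigma|/|\sigma|$.

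By Lemma~\ref{each-factor}, $Dp_J=\alpha p_J$ and $Dp_{u_i}=\alpha_ip_{u_i}$, where
\begin{equation}\label{sum-rule}
\dd\varphi+\alpha+2\sum\nolimits_i\alpha_i=0.
\end{equation}
Lemma~\ref{J-lemma} gives $\dv\alpha\leqslant-|\alpha|^2+C$, so that $\|h_T\alpha\|_2^2\leqslant C+2\|\nabla h_T\|_2\|h_T\alpha\|_2$. Thus $\alpha\in L^2(U_0)$.

Next, put $\mu_i=\frac13\dv u_i$ and $Y=2\sum_i\mu_iu_i$. This field does not depend on the signs of the $u_i$, and $|Y|^2\leqslant8\sum_i\mu_i^2$. Summing Lemma~\ref{u-lemma} over $i$ and using \eqref{sum-rule}, we find that
\[
\dv(\nabla\varphi+\alpha+2Y)\geqslant6\kappa+|Y|^2.
\]
We integrate against $h_T^2$ and use that $\langle\nabla h_T,\nabla\varphi\rangle\geqslant0$. This gives
\begin{align*}
\int h_T^2\big(6\kappa+|Y|^2\big)&\leqslant2\int h_T|\nabla h_T|\big(|\alpha|+2|Y|\big)\\
&\leqslant2\|\nabla h_T\|_2\|\alpha\|_2+4\|\nabla h_T\|_2^2+\int h_T^2|Y|^2.
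\end{align*}
Letting $T\to\infty$ again yields $\vol(U_0)=0$.
\end{proof}

\section{Ergodicity and equidistribution theorems}\label{final-sec}

We can now prove the results announced in the introduction.

\begin{proof}[Proof of Theorem~\ref{degrees}]
Let $\sigma$, $U$, and $\Phi$ be as in Proposition~\ref{spinor-prop}, so that $j=d+1$. Part (b) is Proposition~\ref{small-prop}. Part (c) follows from Proposition~\ref{large-prop}, since $\sigma\not\equiv0$.

If $k=1$, then on $U$ the map $\Phi$ is a unit imaginary quaternion, and left multiplication by it is an orthogonal almost complex structure $J$. By \eqref{F-eqs}, $(\nabla_v\Phi)v=0$ for all real $v$. As $\HH$ is a division algebra, $\nabla\Phi=0$. So $|\sigma|$ is constant on each component of $U$, and each component is therefore closed in $M$. Thus $U=M$, and $J$ is a K\"ahler structure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
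Suppose that the frame flow is not ergodic. By Lemma~\ref{field-lemma}, a finite cover $M'$ carries an invariant normal field of some degree $k=2j-1$. For $j\geqslant4$ we have
\[
\frac j{4j^3-4j^2+1}\leqslant\frac4{193}<\delta.
\]
Hence Theorem~\ref{degrees} shows that $k=1$ and that $M'$ is K\"ahler. The restricted holonomy group $\Hol^0(M)=\Hol^0(M')$ then has dimension at most four, so $\Hol(M)\neq\SO(4)$.

Conversely, suppose that $\Hol(M)\neq\SO(4)$. The proper connected normal subgroups of $\SO(4)$ are the trivial group and the two factors $\SU(2)$, and each of these would force $\Ric=0$ if it were equal to $\Hol^0(M)$. So the normalizer of $\Hol^0(M)$ is a proper closed subgroup of $\SO(4)$, and it contains $\Hol(M)$. The corresponding reduction of $FM$ is preserved by parallel transport. The fiberwise distance to this reduction is a non-constant continuous invariant function, so the flow is not ergodic.

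The statement about mixing is part of Theorem~\ref{reduction}.
\end{proof}

Let $\mathcal{P}(L)$ denote the set of primitive closed geodesics on $M$ of length at most $L$.

\begin{corr}[Equidistribution of holonomy]\label{equid}
Let $M$ be as in Theorem~\ref{main}, and suppose that no finite Riemannian cover of $M$ is K\"ahler. Then, for every interval $I\subseteq[0,\pi]$,
\[
\lim_{L\to\infty}\frac{|\{\gamma\in\mathcal{P}(L):\theta(\gamma)\in I\}|}{|\mathcal{P}(L)|}=\frac2\pi\int_I\sin^2\frac\theta2\,\dd\theta.
\]
\end{corr}

\begin{proof}
By Theorem~\ref{main}, the frame flow is a mixing $\SO(3)$-extension of the geodesic flow. For a topologically mixing compact group extension of an Anosov flow, Parry and Pollicott~\cite{PP}, \cite[Chapter 8]{PPbook} proved that the holonomy classes of closed orbits are equidistributed with respect to Haar measure. The rotation angle on $\SO(3)$ has the stated distribution.
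\end{proof}

\begin{remark}\label{limit-remark}
Pinching is used only to exclude the degrees $k\geqslant7$. By Theorem~\ref{degrees}, a four-dimensional counterexample to the holonomy conjecture would have, on a finite cover, an invariant normal field of degree $7\leqslant k=\mathrm{O}(\delta^{-1/2})$.

The factorization in Section~\ref{factor-sec} does fail at $k=7$. Write a quaternion as a pair $(z,w)\in\C^2$ by taking its first column. The cubic map
\[
g(z,w)=\Big(z^3,\ w\Big(\frac{3+i\sqrt3}2|z|^2+|w|^2\Big)\Big),
\]
of the kind constructed by Wood~\cite{Wood}, satisfies $|g(v)|=|v|^3$. Let $\iota=\mathrm{diag}(i,-i)$. Then $\Phi=g\iota g^*$ is spherical of degree six, and its vector $\chi$ has bidegree $(2,1)$, so Lemma~\ref{peel} does not apply. Further progress by this method would require control of such nonlinear factors in smooth families.
\end{remark}

\end{document}
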